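# Sharp thresholds for approximating outcome probabilities of linear optical circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Outcome probabilities of linear optical circuits are given by permanents, hafnians and Torontonians. Lim and Oh approximated some of them within multiplicative error by log-concave integration, which requires a highly classical input state. In this work, we give a fully polynomial-time randomized approximation scheme (FPRAS) that needs neither classicality nor a positive definite matrix. It approximates the permanent of every complex matrix within operator-norm distance $1/3$ of the identity. It also approximates the hafnian of every complex symmetric matrix within distance $1/3$ of the adjacency matrix of a perfect matching. The constant is optimal: for any larger radius the problem is NP-hard, already for real positive definite permanents. For the Torontonian we enlarge the known tractable range, extend it to complex matrices and prove matching hardness. The algorithm is a Markov chain on complex phases whose transition densities are nonnegative even though the target is complex. As applications, we locate the classicality thresholds for approximating Gaussian boson sampling probabilities and obtain multiplicative approximations for a class of circuits with single-photon or pure squeezed inputs.

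## I. Introduction

The evidence for a quantum advantage in boson sampling rests on the difficulty of approximating outcome probabilities [1–3]. These probabilities are matrix functions, so each family of circuits for which they can be approximated also yields a matrix algorithm. Lim and Oh [4] developed this connection by reshaping quasiprobability distributions. They obtained additive-error estimators and, for sufficiently classical Gaussian states, an FPRAS for certain hafnians and Torontonians. They later improved the additive error for an $M\times M$ hafnian to $\epsilon\|R\|^{M/2}$ and covered arbitrary product inputs [5]. An additive estimate, however, says little about an exponentially small probability.

Multiplicative approximation is known in only a few regimes. There is an FPRAS for nonnegative permanents [6], and one has recently been announced for perfect matchings in general graphs [7]. For complex matrices, Barvinok's interpolation method takes quasi-polynomial time when the entries are close to one or the matrix is diagonally dominant [8, 9]. Mann has given an FPRAS for diagonally dominant permanents [10]. Random matrices with a small nonzero mean are also tractable [11]. Under a purely spectral hypothesis, the best result we know for the permanent is Barvinok's FPRAS for positive definite matrices with eigenvalue ratio at most $2$ [12]. Ref. [4] extends that result to hafnians of squeezed thermal states. General positive semidefinite permanents are NP-hard to approximate [13], and their optimal exponential approximation ratio is now known [14, 15].

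Two questions remain. The algorithms of Refs. [4, 12] integrate a nonnegative function, so they do not apply to a unitary matrix or to a nonclassical state. Is this restriction necessary? Their spectral conditions come from log-concavity, which is only a sufficient condition for efficiency. Where does the problem actually become hard?

In this work we answer both questions (Table I). We replace the phase-space integral by a generating function with one complex variable per mode, on which each detector acts as a linear functional. Our main technical observation is that, with the other variables fixed, the normalized functional is an average against a probability density on the unit circle. This defines a Markov chain, and the Schwarz lemma shows that its expectations converge quickly.

Two earlier ideas are close to this one. Salcedo proposed sampling complex weights through positive representations of their one-variable conditionals [16]. Liu, Wang, Yin and Yu used Glauber dynamics with complex transition weights to prove the absence of zeros [17]. The new ingredients here are a choice of variables in which positivity holds up to the hardness threshold, and a convergence proof that needs only an operator-norm bound.

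| Function | Earlier spectral condition for an FPRAS | This work | Any larger radius |
|---|---|---|---|
| $\mathrm{Per}(B)$ | $B$ positive definite, $\lambda_+\le2\lambda_-$ [12, 4] | complex $B$, $\lVert B-\mu I\rVert\le\lvert\mu\rvert/3$ | NP-hard |
| $\mathrm{Haf}(A)$ | $XA$ positive definite of squeezed thermal form, $\lambda_+\le2\lambda_-$ [4] | complex symmetric $A$, $\lVert A-\mu X\rVert\le\lvert\mu\rvert/3$ | NP-hard |
| $\mathrm{Tor}(O)$ | $O$ positive definite of thermal or squeezed thermal form, $1-\lambda_+\ge(1-\lambda_-)^2/\lambda_-$ [4] | complex $O$, $\lVert O-\mu I\rVert\le\rho$, $1-\lambda_+\ge(1-\lambda_-)^2$ | NP-hard |

*Table I. In the second column, $\lambda_\pm$ are the extreme eigenvalues. In the third, $\lambda_\pm=\mu\pm\rho$. The matrix $X$ is defined in Eq. (1). The last two columns are proved here.*

## II. Summary of results

Section III fixes the notation. We then establish the following.

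- A positive Markov chain for complex detector functionals (Section IV A), and the approximation scheme built on it (Section IV B).
- An FPRAS for complex hafnians, permanents and Torontonians in the ranges of Table I, where none of them vanishes (Section IV C, Theorems 1–3).
- NP-hardness immediately outside these ranges (Theorem 4).
- Sharp classicality thresholds for Gaussian boson sampling, and tractable circuits with nonclassical inputs (Section IV D, Theorem 5 and Corollary 1).

## III. Background

### A. Outcome probabilities and matrix functions

For matrices, $\|\cdot\|$ is the operator norm. For a $2M\times2M$ matrix $O$ and $S\subseteq[M]$, the principal submatrix $O_S$ keeps the indices $i$ and $i+M$ for $i\in S$. We put

$$X=\begin{pmatrix}0&I_M\\ I_M&0\end{pmatrix},\qquad \mathrm{Tor}(O)=\sum_{S\subseteq[M]}(-1)^{M-|S|}\det(I-O_S)^{-1/2}.\tag{1}$$

Whenever $\|Y\|<1$, the branch is fixed by $\det(I-Y)^{-1/2}=\exp\sum_{k\ge1}\mathrm{Tr}(Y^k)/2k$.

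Consider a zero-mean Gaussian state with covariance matrix $V$ in the basis of annihilation and creation operators, with $V=I/2$ for the vacuum. The matrix $O=I-(V+I/2)^{-1}$ is Hermitian and $XO$ is symmetric. Let $p_1(S)$ be the probability of one photon in each mode of $S$ and none elsewhere. Let $p_{\rm on}(S)$ be the probability that exactly the threshold detectors in $S$ click. Then [2, 3]

$$p_1(S)=\frac{\mathrm{Haf}((XO)_S)}{\sqrt{\det(V+I/2)}},\qquad p_{\rm on}(S)=\frac{\mathrm{Tor}(O_S)}{\sqrt{\det(V+I/2)}}.\tag{2}$$

If the spectrum of $2V$ lies in $[s_-,s_+]$, that of $O$ lies in $[\lambda_-,\lambda_+]$, where

$$\lambda_\pm=\frac{s_\pm-1}{s_\pm+1}.\tag{3}$$

The least eigenvalue of $2V$ is the classicality used in Ref. [4]. An interferometer does not change the spectrum of $V$.

### B. Multiplicative-error approximation

An FPRAS for a complex number $Z$ returns $\hat Z$ with $|\hat Z-Z|\le\epsilon|Z|$ with probability at least $1-\delta$. Here $0<\epsilon,\delta<1$, and the time is polynomial in the input size, $1/\epsilon$ and $\log\delta^{-1}$. Such a scheme also gives an FPRAS for $|Z|^2$.

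Our explicit running times count arithmetic operations, and $\tilde O$ hides logarithmic factors. Finite precision is treated in Appendix B.

## IV. Results

### A. A positive Markov chain for complex weights

Let $K$ be any complex $2M\times2M$ matrix with $\|K\|\le1$. For $x\in\mathbb C^M$ let $D=\mathrm{diag}(x_1,\dots,x_M,x_1,\dots,x_M)$, and define

$$F(z,x)=\det(I-zDK)^{-1/2}.\tag{4}$$

This function is holomorphic and nonzero for $|z|\,\|x\|_\infty<1$. We mostly work on

$$\Omega=\{(z,x):|z|<1,\ |z|\,\|x\|_\infty<1\}.$$

A detector is described by numbers $0\le q<1$ and $b>0$ through the functional

$$T\varphi=\varphi(0)+b\,\Delta\varphi,\qquad \Delta\varphi=\frac{\varphi(q)-\varphi(0)}{q},\tag{5}$$

with $\Delta\varphi=\varphi'(0)$ when $q=0$. We use two choices.

- **(a) Single-photon detection:** $q=0$ and $b=1/3$.
- **(b) Threshold detection:** $q=\rho/(1-\mu)$ and $b=q/\mu$. Here $\lambda_\pm=\mu\pm\rho$ satisfy $0<\lambda_-<\lambda_+<1$ and

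$$\lambda_+\le2\lambda_--\lambda_-^2.\tag{6}$$

Let $T_i$ act on the variable $x_i$, and put

$$\mathcal T=T_1\cdots T_M,\qquad Z(z)=\mathcal TF(z,\cdot).$$

Then $Z(0)=1$, and $Z$ is holomorphic for $q|z|<1$. Section IV C shows that each of our matrix functions is an explicit multiple of $Z(1)$.

The other modes influence mode $i$ only through a $2\times2$ contraction.

**Lemma 1.** For each $i$ there is a $2\times2$ matrix $W_i$, holomorphic on $\Omega$ and independent of $x_i$, such that $\|W_i\|\le1$ and

$$F=F|_{x_i=0}\;\det(I_2-zx_iW_i)^{-1/2}.$$

**Lemma 2.** In cases (a) and (b), $T_iF$ has no zero on $\Omega$. With $\tau_i=bF|_{x_i=q}/T_iF$, we have

$$w_i(\xi):=1+2\,\mathrm{Re}\,\frac{\tau_i}{\xi-q}\ \ge\ 0\qquad\text{for all }|\xi|=1.\tag{7}$$

*Proof of Lemmas 1 and 2.* See Appendix A. ∎

For $q=0$, Eq. (7) is the classical kernel associated with Rogosinski's radius $1/2$ [18], and it is nonnegative exactly when $|\tau_i|\le1/2$. Lemma 1 gives $|\tau_i|\le b/(1-b)$. This is where the constant $1/3$ comes from.

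For $\varphi$ holomorphic on $\Omega$, define

$$P_i\varphi=\frac{T_i(F\varphi)}{T_iF}.$$

This function is holomorphic on $\Omega$ and independent of $x_i$. The product rule $\Delta(F\varphi)=\varphi(0)\Delta F+F(q)\Delta\varphi$ gives

$$P_i\varphi=\varphi|_{x_i=0}+\tau_i\Delta_i\varphi=\int_0^{2\pi}\varphi|_{x_i=e^{\mathrm i\theta}}\;w_i(e^{\mathrm i\theta})\,\frac{d\theta}{2\pi}.\tag{8}$$

For the second equality, expand $(\xi-q)^{-1}=\sum_{k\ge1}q^{k-1}\xi^{-k}$. Integrating $\varphi$ against this series gives $\Delta_i\varphi$. The conjugate series has only positive powers of $\xi$ and contributes zero.

Thus $w_i$ is a probability density, and $P_i$ is the transition operator that redraws $x_i$ from it. A *sweep* redraws $x_1,\dots,x_M$ in this order, and its operator is $\mathcal P=P_1\cdots P_M$. Since $\mathcal P$ is an average, it does not increase the norm

$$\|\varphi\|=\sup\{|\varphi(z,x)|:|z|<1,\ \|x\|_\infty\le1\}.$$

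**Lemma 3.** Let $\varphi$ be holomorphic on $\Omega$ with $\|\varphi\|<\infty$. Let $\varphi_k(z)=(\mathcal P^k\varphi)(z,0)$ be its expectation after $k$ sweeps started from $x=0$. Then, for $|z|<1$,

$$|\mathcal T(F\varphi)|\le\|\varphi\|\,|Z(z)|,\tag{9}$$

$$|\mathcal T(F\varphi)-Z(z)\varphi_k(z)|\le2\|\varphi\|\,|z|^k\,|Z(z)|.\tag{10}$$

*Proof.* We first show by induction that

$$\mathcal P^k\varphi=\varphi_k(z)+z^k\chi_k(z,x)\tag{11}$$

with $\chi_k$ holomorphic on $\Omega$. The case $k=0$ is trivial. The operator $\mathcal P$ fixes constants and commutes with multiplication by functions of $z$, so Eq. (11) gives

$$\mathcal P^{k+1}\varphi=\varphi_k+z^k\mathcal P\chi_k.$$

At $z=0$ we have $F\equiv1$ and hence $\mathcal P=\mathcal T$. Therefore $(\mathcal P\chi_k)(0,x)$ does not depend on $x$. It follows that $(\mathcal P\chi_k)(z,x)-(\mathcal P\chi_k)(z,0)$ is divisible by $z$, and the quotient is $\chi_{k+1}$.

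Since $\mathcal P$ does not increase the norm, $\|z^k\chi_k\|\le2\|\varphi\|$. The Schwarz lemma in the variable $z$ then gives $\|\chi_k\|\le2\|\varphi\|$.

Next, $P_i\varphi$ is independent of $x_i$, so $T_i(FP_i\varphi)=(T_iF)P_i\varphi=T_i(F\varphi)$. The $T_i$ commute, so $\mathcal T(FP_i\varphi)=\mathcal T(F\varphi)$ for every $i$ and every holomorphic $\varphi$. Together with Eq. (11) this yields

$$\mathcal T(F\varphi)=Z(z)\varphi_k(z)+z^k\,\mathcal T(F\chi_k).\tag{12}$$

Fix $z$. By Cauchy's formula, $\mathcal T$ is bounded with respect to the supremum norm on the closed unit polydisc. Hence $\mathcal T(F\chi_k)$ is bounded uniformly in $k$. Letting $k\to\infty$ in Eq. (12) and using $|\varphi_k|\le\|\varphi\|$ proves Eq. (9). Applying Eq. (9) to $\chi_k$ in Eq. (12) proves Eq. (10). ∎

The lemma does not assume that $Z(z)\ne0$. We deduce this next.

### B. Improved approximation scheme

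**Proposition 1.** Assume (a) or (b), and put $L=M/(1-q)$. Then $Z$ has no zero in the closed unit disc, and $|Z'/Z|\le L$ there. Moreover, $Z(1)$ can be approximated within multiplicative error $\epsilon$, with probability at least $1-\delta$, in $\tilde O\big((M^3+L)L^2\epsilon^{-2}\log\delta^{-1}\big)$ operations.

*Proof.* Define

$$g_i=\tfrac12\mathrm{Tr}\big[W_i(I_2-zqW_i)^{-1}\big],\qquad \Psi=\sum_{i=1}^M\tau_ig_i.\tag{13}$$

By Lemma 1, $|g_i|\le1/(1-q)$ and $\partial_{x_i}F|_{x_i=q}=zg_iF|_{x_i=q}$. By Eq. (8), $\tau_i=P_ix_i$, so $|\tau_i|\le1$. Hence $\|\Psi\|\le L$.

The function $F$ depends on $(z,x)$ only through $zx$, so $z\partial_zF=\sum_ix_i\partial_{x_i}F$. Since $\tau_ig_i$ is independent of $x_i$,

$$T_i(x_i\partial_{x_i}F)=b\,\partial_{x_i}F|_{x_i=q}=z\,\tau_ig_i\,T_iF=z\,T_i(F\tau_ig_i).$$

Applying the remaining functionals and summing over $i$ gives $Z'=\mathcal T(F\Psi)$.

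Equation (9) now gives $|Z'|\le L|Z|$ on the open disc. At a zero of $Z$ the ratio $h=Z'/Z$ would have a pole, so there is no zero in the open disc. Integrating $h$ gives $|Z|\ge e^{-L}$, and this bound extends to the closed disc by continuity. In particular,

$$Z(1)=\exp\int_0^1h(z)\,dz.$$

By Eq. (10), the value of $\Psi$ after $k$ sweeps estimates $h(z)$ with bias at most $2L|z|^k$. Its modulus is at most $L$. Averaging independent such estimates over $O(L^2/\epsilon^2)$ grid points estimates the integral within $O(\epsilon)$. Appendix B gives the constants and the operation count. ∎

### C. Application I: algorithms for matrix functions

#### 1. Multiplicative-error algorithms

**Theorem 1 (FPRAS for complex hafnians).** Let $A$ be a $2M\times2M$ complex symmetric matrix, and let $\mu\in\mathbb C\setminus\{0\}$ be given with

$$\|A-\mu X\|\le|\mu|/3.$$

Then $\mathrm{Haf}(A)\ne0$, and $\mathrm{Haf}(A)$ has an FPRAS using $\tilde O(M^5\epsilon^{-2}\log\delta^{-1})$ operations.

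*Proof.* Use choice (a). Write $A=\mu(X+bE)$ with $\|E\|\le1$, and put $K=XE$. We claim that

$$Z(1)=\sum_{S\subseteq[M]}b^{|S|}\,\mathrm{Haf}(E_S)=\mathrm{Haf}(X+bE).$$

The first equality is a case of the hafnian master theorem [19]. To check it, let $E$ be real and positive definite, and let $y$ be a centered Gaussian vector with covariance $E$. For small $x$ we have $F(1,x)=\mathbb E\exp\sum_ix_iy_iy_{i+M}$. Therefore $Z(1)=\mathbb E\prod_i(1+by_iy_{i+M})$, and Wick's formula gives the sum. Both sides are polynomials in the entries of $E$, so the identity holds for all complex symmetric $E$.

The second equality follows by expanding each perfect matching according to which of its edges take their weight from $X$. Hence $\mathrm{Haf}(A)=\mu^MZ(1)$, and Proposition 1 applies with $L=M$. ∎

**Theorem 2 (FPRAS for complex permanents).** Let $B$ be an $M\times M$ complex matrix, and let $\mu\ne0$ be given with $\|B-\mu I\|\le|\mu|/3$. Then $\mathrm{Per}(B)\ne0$, and $\mathrm{Per}(B)$ has an FPRAS with the same running time.

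*Proof.* The matrix $A=\begin{pmatrix}0&B\\B^T&0\end{pmatrix}$ satisfies $\mathrm{Haf}(A)=\mathrm{Per}(B)$ and $\|A-\mu X\|=\|B-\mu I\|$. ∎

The earlier spectral results are Hermitian cases of these theorems. A Hermitian matrix with spectrum in $[\lambda,2\lambda]$ is within $\mu/3$ of $\mu I$ for $\mu=3\lambda/2$, which recovers Ref. [12].

Theorem 3 of Ref. [4] concerns $A=XO$ for squeezed thermal states with $s_\pm=(2n+1)e^{\pm2r_{\max}}$. By Eq. (3), the inequality $\lambda_+\le2\lambda_-$ then reads

$$(2n+1)^2-6(2n+1)\sinh2r_{\max}-1\ge0.$$

Solving for $n$ gives exactly the condition stated there.

Theorem 2 also covers matrices far from the diagonally dominant ones of Refs. [9, 10]. It applies to $I+U/3$ for every unitary $U$, and the off-diagonal absolute row sums of such a matrix can be of order $\sqrt M$.

There is a deterministic consequence as well. If $1/3$ is replaced by $t/3$ with a fixed $t<1$, the target is $\mu^MZ(t)$ for a suitable contraction $K$. The Taylor coefficients of $\log Z$ are at most $M$ in modulus, so $O(\log(M/\epsilon))$ of them suffice. Computing them from small principal submatrices, as in Ref. [8], takes time $M^{O(\log(M/\epsilon))}$.

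**Theorem 3 (FPRAS for complex Torontonians).** Let $\lambda_\pm=\mu\pm\rho$ satisfy $0<\lambda_-<\lambda_+<1$ and Eq. (6). Let $O$ be a complex $2M\times2M$ matrix with $\|O-\mu I\|\le\rho$. Then $\mathrm{Tor}(O)\ne0$. It can be approximated within multiplicative error $\epsilon$, with probability at least $1-\delta$, in time polynomial in $M$, $1/\epsilon$, $\log\delta^{-1}$ and $1/(1-\lambda_-)$.

*Proof.* Use choice (b) and write $O=\mu I+\rho K$. If $\mathbf 1_S$ is the indicator vector of $S$, then

$$\det(I-O_S)^{-1/2}=(1-\mu)^{-|S|}F(1,q\mathbf 1_S).$$

So $\mathrm{Tor}(O)$ is obtained from $F(1,\cdot)$ by applying, in every variable, the functional

$$\varphi\mapsto\frac{\varphi(q)}{1-\mu}-\varphi(0)=\frac{\mu}{1-\mu}\,T\varphi.$$

Hence $\mathrm{Tor}(O)=[\mu/(1-\mu)]^MZ(1)$. Equation (6) says that $1-\lambda_+\ge(1-\lambda_-)^2$, so $1-q=(1-\lambda_+)/(1-\mu)\ge1-\lambda_-$. Proposition 1 therefore applies with $L\le M/(1-\lambda_-)$. ∎

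The condition of Ref. [4] is $1-\lambda_+\ge(1-\lambda_-)^2/\lambda_-$, which can hold only if $\lambda_-\ge1/2$. Theorem 3 thus has a strictly larger range even for positive definite matrices, and it allows every $\lambda_-\in(0,1)$.

#### 2. Optimality

**Theorem 4 (Hardness beyond the thresholds).** Fix rational numbers $0<\lambda_-<\lambda_+<1$ and a constant $\zeta>0$. Let $B$ range over rational symmetric $M\times M$ matrices with spectrum in $[\lambda_-,\lambda_+]$. It is NP-hard to approximate the following within a factor $\exp(M^{1-\zeta})$:

1. $\mathrm{Per}(B)$, if $\lambda_+>2\lambda_-$.
2. $\mathrm{Tor}(B\oplus B)$, if $\lambda_+>2\lambda_--\lambda_-^2$.

*Proof.* See Appendix C. ∎

Consequently, unless $\mathrm{NP}=\mathrm{RP}$, no larger constant can replace $1/3$ in Theorems 1 and 2, and Eq. (6) cannot be relaxed in Theorem 3. The ratio $2$ of Ref. [12] is also optimal. By comparison, the hard instances of Ref. [13] are singular.

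The radius $1/3$ is optimal for nonvanishing too, with no complexity assumption. Let $J_M$ be the all-ones matrix. Expanding in principal submatrices gives

$$\mathrm{Per}\Big(I+\frac{z}{M}J_M\Big)=M!\Big(\frac zM\Big)^M\sum_{j=0}^M\frac{(M/z)^j}{j!}.$$

Szegő [20] showed that the zeros of the polynomials $\sum_{j\le M}(Mw)^j/j!$ accumulate at every point of the curve $|we^{1-w}|=1$, $|w|\le1$. This curve contains $w=1$, so the permanent has zeros $z_M\to1$ along a sequence of sizes. The matrices $\frac23(I+z_MJ_M/M)$ then have permanent zero, and their distance from $I$ tends to $1/3$.

### D. Application II: boson sampling probabilities

**Theorem 5 (Classicality thresholds).** Fix rational numbers $1<s_-<s_+$, and consider all zero-mean Gaussian states for which the spectrum of $2V$ lies in $[s_-,s_+]$.

1. With photon-number detection, every (marginal) probability of an outcome with at most one photon per measured mode has an FPRAS if $(3-s_-)(3+s_+)\le8$.
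2. With threshold detection, every (marginal) outcome probability has an FPRAS if $(s_-+1)^2\ge2(s_++1)$.

If either inequality fails, the corresponding approximation problem is NP-hard, already for thermal inputs.

*Proof.* By Eq. (3), the two inequalities are $\lambda_+\le2\lambda_-$ and Eq. (6), respectively. Taking a marginal replaces $V$ by a principal submatrix, and Eq. (2) involves a principal submatrix of the resulting $O$. Both steps preserve the spectral bounds, so Theorems 1 and 3 apply.

Conversely, let $B$ be as in Theorem 4, with eigenvalues $\lambda_i$. Then $O=B\oplus B$ describes thermal states with mean photon numbers $\lambda_i/(1-\lambda_i)$ sent through a real interferometer. For $S=[M]$, the probabilities in Eq. (2) are $\det(I-B)\,\mathrm{Per}(B)$ and $\det(I-B)\,\mathrm{Tor}(B\oplus B)$. ∎

In part 1 the sufficient condition agrees with that of Ref. [4] on the states treated there, and the converse is new. Part 2 also improves the sufficient condition.

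For example, take maximal squeezing $r>0$, transmissivity $\eta$ and thermal noise $n_{\rm th}$, so that $s_\pm=\eta e^{\pm2r}+(1-\eta)(2n_{\rm th}+1)$. The condition in part 2 becomes

$$s_-\ge\sqrt{1+4\eta\sinh2r}.$$

At $\eta=1/2$ and $r=1$, this lowers the required $n_{\rm th}$ from about $3.79$ [4] to about $2.31$.

Theorem 5 is a worst-case statement over interferometers. When the interferometer is restricted, Theorems 1 and 2 also reach nonclassical inputs.

**Corollary 1.** Each of the following quantities is nonzero and has an FPRAS.

1. The amplitude $\mathrm{Per}(U)$ for one photon per mode at both input and output, where $U=e^{-\mathrm iH}$ and $H$ is a given Hermitian matrix with $\|H\|\le\arcsin(1/3)$.
2. The probability of one photon per mode when $M$ two-mode squeezed vacua, of any common squeezing $r>0$, pass through a $2M$-mode interferometer $U$ with $\|U-I\|\le1/6$.

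*Proof.* For part 1, put $\theta=\arcsin(1/3)$. Every eigenphase $\phi$ of $U$ satisfies

$$|e^{\mathrm i\phi}\cos\theta-1|^2=1+\cos^2\theta-2\cos\theta\cos\phi\le\sin^2\theta.$$

So Theorem 2 applies with $\mu=1/\cos\theta$.

For part 2, the probability is $|\mathrm{Haf}(R)|^2/\cosh^{2M}r$ with $R=(\tanh r)\,UXU^T$ [2]. Since $\|UXU^T-X\|\le2\|U-I\|\le1/3$, Theorem 1 applies. ∎

Neither part assumes locality or sparsity of the circuit. These quantities can be exponentially small in $M$, in which case an inverse-polynomial additive error gives no relative accuracy.

## V. Discussion

The multiplicative-error algorithms of Refs. [4, 12] for permanents and hafnians extend from positive definite matrices to full complex operator-norm balls, with no loss in the radius. For both kinds of detector, the bound that guarantees a nonnegative transition density coincides with the onset of NP-hardness.

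The optimality proved here concerns the worst case over a norm ball or spectral interval, so structured matrices outside these sets may still be tractable. We do not improve the additive-error bounds for general matrices. Haar-random circuits also lie outside our range, and the average-case hardness conjectures for boson sampling are unaffected.

Two problems remain open. One is to find the sharp radius for outcomes with several photons per mode, whose functionals involve higher derivatives. The other is to replace the quasi-polynomial deterministic algorithm by a polynomial one.

## Appendix A: Single-mode estimates (Proofs of Lemmas 1 and 2)

### 1. Reduction to one mode

Place the indices $i$ and $i+M$ first, and write

$$K=\begin{pmatrix}K_{11}&K_{12}\\K_{21}&K_{22}\end{pmatrix},\qquad D=x_iI_2\oplus D'.$$

On $\Omega$ we have $\|zD'\|<1$. The Schur complement formula gives

$$\det(I-zDK)=\det(I-zD'K_{22})\,\det(I_2-zx_iW_i),$$

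where

$$W_i=K_{11}+K_{12}(I-zD'K_{22})^{-1}zD'K_{21}.$$

The branches of the inverse square roots agree at $x_i=0$, and hence for all admissible $x_i$ by continuity.

To bound $W_i$, take $u\in\mathbb C^2$ and put

$$v=(I-zD'K_{22})^{-1}zD'K_{21}u,\qquad v'=K_{21}u+K_{22}v.$$

Then $v=zD'v'$, so $\|v\|\le\|v'\|$. The contraction $K$ maps $(u,v)$ to $(W_iu,v')$. Therefore

$$\|W_iu\|^2+\|v'\|^2\le\|u\|^2+\|v\|^2\le\|u\|^2+\|v'\|^2,$$

which proves Lemma 1.

Below, $a_1$ and $a_2$ are the eigenvalues of $zW_i$. They satisfy $|a_j|<1$, and

$$F=F|_{x_i=0}\,(1-a_1x_i)^{-1/2}(1-a_2x_i)^{-1/2}$$

with principal branches.

### 2. Single-photon detection

In case (a),

$$T_iF=F|_{x_i=0}\Big[1+\frac{a_1+a_2}{6}\Big].$$

The bracket has modulus at least $2/3$. Thus $T_iF\ne0$ and $|\tau_i|\le1/2$, so $w_i\ge1-2|\tau_i|\ge0$.

### 3. Threshold detection

We first show that the disc $\{y:|y-1|\le q\}$ is closed under principal geometric means. Write $y=e^{t+\mathrm i\theta}$ with $|\theta|<\pi/2$. Membership in the disc is equivalent to

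$$e^t+(1-q^2)e^{-t}-2\cos\theta\le0.$$

The left side is convex in $(t,\theta)$ on this strip, which proves the claim.

Consequently, for some $a$ with $|a|\le1$,

$$\frac{F|_{x_i=0}}{F|_{x_i=q}}=(1-qa_1)^{1/2}(1-qa_2)^{1/2}=1-qa.$$

Using $b/q=1/\mu$ and $q(1-\mu)=\rho$, we obtain

$$T_iF=\frac{\lambda}{\mu}F|_{x_i=q},\qquad \tau_i=\frac q\lambda,\qquad \lambda=1-(1-\mu)(1-qa)=\mu+\rho a.$$

Since $|\lambda|\ge\mu-\rho>0$, we have $T_iF\ne0$.

Put $u=q/(\xi-q)$. Then $|\lambda|^2w_i(\xi)=|\lambda+u|^2-|u|^2$. Also $\mu+u=(\mu\xi+\rho)/(\xi-q)$, so

$$|\lambda+u|-|u|\ \ge\ |\mu+u|-\rho-|u|\ \ge\ \frac{(\mu-\rho)-\rho(1+q)-q}{|\xi-q|}.$$

The last numerator, multiplied by $1-\mu$, equals

$$(\mu-2\rho)(1-\mu)-\rho(1+\rho)=\mu-3\rho-(\mu-\rho)^2=2\lambda_--\lambda_+-\lambda_-^2.$$

This is nonnegative by Eq. (6), which completes the proof of Lemma 2.

## Appendix B: Error and running time (Proof of Proposition 1)

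**Algorithm.** Set

$$N=\lceil256L^2/\epsilon^2\rceil,\qquad z_j=\frac jN,\qquad k_j=\Big\lceil\frac{\ln(16L/\epsilon)}{1-z_j}\Big\rceil\qquad(0\le j<N).$$

For each $j$ independently, start from $x=0$, perform $k_j$ sweeps at $z=z_j$, and evaluate $\Psi$. Let $Y$ be the mean of these $N$ values.

**Error.** There are three contributions.

1. By Eq. (10), the $j$th value has bias at most $2Lz_j^{k_j}\le\epsilon/8$ as an estimate of $h(z_j)$.
2. Cauchy's estimate gives $|h'(z)|\le L/(1-z)$ on $[0,1)$. We use this on the first $N-1$ grid intervals and $|h|\le L$ on the last one, and obtain
$$\Big|\int_0^1h\,dz-\frac1N\sum_jh(z_j)\Big|\le\frac{L(\ln N+2)}N\le\frac{2L}{\sqrt N}\le\frac\epsilon8.$$
3. Independence gives $\mathbb E|Y-\mathbb EY|^2\le L^2/N$. By Chebyshev's inequality, $|Y-\mathbb EY|\le\epsilon/8$ with probability at least $3/4$.

Thus $|Y-\log Z(1)|\le3\epsilon/8$ with probability at least $3/4$, where $\log Z(1)=\int_0^1h\,dz$. Repeat the procedure $O(\log\delta^{-1})$ times and take the medians of the real and imaginary parts. With probability at least $1-\delta$, the result $\hat Y$ has error at most $3\sqrt2\,\epsilon/8<0.54\epsilon$. Then

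$$\big|e^{\hat Y}/Z(1)-1\big|\le e^{0.54\epsilon}-1\le\epsilon.$$

**Operation count.** One repetition uses

$$\sum_jk_j\le N+N(1+\ln N)\ln(16L/\epsilon)$$

sweeps. When $x_i=0$, the matrix $W_i$ is the $2\times2$ diagonal block of $K(I-zDK)^{-1}$ belonging to mode $i$. Changing $x_i$ is an update of rank at most two and costs $O(M^2)$ operations.

Since $w_i\le1+2/(1-q)$, rejection sampling from the uniform distribution on the circle takes $O(1/(1-q))$ trials in expectation. A sweep, or an evaluation of $\Psi$, therefore costs $O(M^3+L)$ in expectation. To obtain a worst-case bound, abort any repetition that exceeds $20$ times its expected-cost bound. This adds at most $0.05$ to its failure probability, so the median step still applies.

**Precision.** Couple the ideal algorithm to one that truncates its uniform random numbers to $\ell$ bits and evaluates $w_i$ and $\Psi$ afresh to $\ell$ bits. Every accepted angle is a new uniform proposal. Rounding therefore cannot accumulate along the trajectory unless it changes an acceptance decision.

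On the grid, $\|(I-zDK)^{-1}\|\le N$. The denominators of $\tau_i$ in Appendix A have modulus at least $2/3$ in case (a) and at least $\lambda_-$ in case (b). Hence $w_i$ and $\Psi$ are Lipschitz in the angles, with a constant $\Lambda$ polynomial in $N$ and, in case (b), in $1/\lambda_-$.

Until the two runs first disagree, each decision differs with probability $O(\Lambda2^{-\ell})$. By a union bound, it suffices to take $\ell$ logarithmic in $\Lambda$ and the number of trials. The total disagreement probability is then below $0.01$, and the rounding error in $Y$ is below $0.01\epsilon$. Both fit within the slack above, so the bit complexity is polynomial as well.

## Appendix C: Hardness (Proof of Theorem 4)

We reduce from 3-colorability of connected graphs. As in Ref. [13], repeating modes concentrates an integral near the solutions of a combinatorial problem. Blocks just above a mean-field transition were used in a similar way to prove a spectral hardness threshold for the Ising model [21].

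### 1. Integral representation

Treat the two parts together by setting

$$\begin{aligned}&\text{part 1:}&&\sigma=\lambda_-,&&f(t)=\lambda_-(1+t);\\&\text{part 2:}&&\sigma=1-\lambda_-,&&f(t)=\frac{e^t}{1-\lambda_-}-1.\end{aligned}$$

Let $B=\lambda_-I+\sigma\Gamma$ with $\Gamma$ real and positive semidefinite, and assume $\|\Gamma\|<1$ in part 2. Let $\alpha$ be a centered circular complex Gaussian vector with covariance $\Gamma$. For the principal submatrix $\Gamma[S]$, Wick's formula and Gaussian integration give, respectively,

$$\mathbb E\prod_{i\in S}|\alpha_i|^2=\mathrm{Per}\,\Gamma[S],\qquad \mathbb E\exp\sum_{i\in S}|\alpha_i|^2=\frac1{\det(I-\Gamma[S])}.$$

We use the first identity in part 1 and the second in part 2. Expanding over subsets shows that the target quantity is, in both parts,

$$Q(B)=\mathbb E\prod_if(|\alpha_i|^2).\tag{C1}$$

Put $\nu=\sigma/(\lambda_+-\lambda_-)$ and $\psi(t)=\ln f(t)-\nu t$. In the two parts,

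$$\psi'(t)=\frac1{1+t}-\nu\qquad\text{and}\qquad\psi'(t)=\frac{e^t}{e^t-1+\lambda_-}-\nu.$$

The hypotheses give $0<\nu<1$ in part 1 and $1<\nu<1/\lambda_-$ in part 2. In both parts, therefore, $\psi'(0)>0$, $\psi''<0$, and $\psi'$ has a finite negative limit. So $\psi$ has a unique maximum at some $t=\beta^2$ with $\beta>0$.

The ratio $[\psi(\beta^2)-\psi(s^2)]/(s-\beta)^2$ extends to a continuous positive function on $[0,\infty)$, with a finite positive limit at infinity. Hence there are constants $c_1,c_2>0$ with

$$c_1(s-\beta)^2\le\psi(\beta^2)-\psi(s^2)\le c_2(s-\beta)^2\qquad(s\ge0).\tag{C2}$$

All constants $c_j$ depend only on $\lambda_\pm$.

### 2. The instance

Given a connected graph $G$, introduce a complex variable $y_j$ for each vertex and each edge, $n$ variables in total. Define an integer positive semidefinite matrix $H$ by

$$y^\dagger Hy=\sum_{e=\{u,v\}}|y_u+y_v+y_e|^2.$$

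It satisfies $\|H\|\le\mathrm{Tr}\,H\le3n$. For an integer $m$ chosen below, set

$$\Gamma=(\nu I+H)^{-1}\otimes\frac{J_m}m,\qquad M=nm.$$

Then $0\preceq\Gamma\preceq I/\nu$. Hence $B$ is rational with spectrum in $[\lambda_-,\lambda_+]$, and $\|\Gamma\|<1$ in part 2.

The vector $\alpha$ consists of $m$ copies of each coordinate of a complex Gaussian vector $y$ with covariance $[m(\nu I+H)]^{-1}$. Equation (C1) becomes

$$Q(B)=\Big(\frac m\pi\Big)^n\det(\nu I+H)\,e^{mn\psi(\beta^2)}\,\mathcal I,\qquad \mathcal I=\int_{\mathbb C^n}e^{-m\mathcal E(y)}\,d^{2n}y,\tag{C3}$$

where

$$\mathcal E(y)=\sum_j\big[\psi(\beta^2)-\psi(|y_j|^2)\big]+y^\dagger Hy\ \ge\ 0.$$

The prefactor of $\mathcal I$ can be computed within a factor of $2$ in time polynomial in $n$ and $m$.

### 3. Colorable graphs

Identify the three colors with the cube roots of unity, and give each edge the color missing from its endpoints. Multiplying by $\beta$ gives a vector $y^*$ with $|y_j^*|=\beta$ and $Hy^*=0$. By Eq. (C2),

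$$\mathcal E(y^*+v)\le(c_2+3n)\|v\|^2.$$

Therefore

$$\mathcal I\ge\Big(\frac{\pi}{m(c_2+3n)}\Big)^n.\tag{C4}$$

### 4. Non-colorable graphs

Define $\gamma=c_3/n^2$ by

$$\frac{(1+3/\sqrt{c_1})\sqrt\gamma}{\beta}=\frac1{4n}.$$

We show that $G$ is 3-colorable whenever some $y$ has $\mathcal E(y)\le\gamma$.

Write $y_j=|y_j|\xi_j$ with $|\xi_j|=1$. By Eq. (C2), $\big||y_j|-\beta\big|\le\sqrt{\gamma/c_1}$ for every $j$. Every edge $e=\{u,v\}$ also has $|y_u+y_v+y_e|\le\sqrt\gamma$. The triangle inequality gives

$$|\xi_u+\xi_v+\xi_e|\le\frac1{4n}.$$

Let $\theta\in[0,\pi]$ be the angle between $\xi_u$ and $\xi_v$. Then $|2\cos(\theta/2)-1|\le1/(4n)$. The derivative of $2\cos(\theta/2)$ has modulus greater than $1/2$ wherever this function is at most $3/2$. Hence $|\theta-2\pi/3|\le1/(2n)$.

Rotate all phases so that one vertex has $\xi=1$. Following paths of length less than $n$ from this vertex shows that every vertex phase is within angle $1/2$ of a cube root of unity. Take that root as the color of the vertex. Two vertices of the same color are at angle at most $1$, whereas adjacent vertices are at angle at least $2\pi/3-1/2>1$. The coloring is therefore proper.

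If $G$ is not 3-colorable, then $\mathcal E>\gamma$ everywhere. With $c_4=\int_{\mathbb C}e^{-c_1(|y|-\beta)^2}d^2y$, we obtain

$$\mathcal I\le e^{-(m-1)\gamma}\int_{\mathbb C^n}e^{-\mathcal E(y)}\,d^{2n}y\le e^{-(m-1)\gamma}\,c_4^{\,n}.\tag{C5}$$

### 5. The gap

Take $m=n^k$, where $k\ge4$ is a fixed integer with $(k+1)\zeta>3$. The logarithm of the ratio between the bounds (C4) and (C5) is at least

$$c_3n^{k-2}-O(n\log n).$$

On the other hand, $M^{1-\zeta}=n^{(k+1)(1-\zeta)}=o(n^{k-2})$. For all sufficiently large $n$, an approximation of $Q(B)$ within a factor $\exp(M^{1-\zeta})$ therefore decides, through Eq. (C3), whether $G$ is 3-colorable. ∎
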